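\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hn}{\mathbb{H}^n}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\operatorname{Vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\mass}{\mathbf{M}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Entropy and Hausdorff volume of length spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Z$ be a compact length space homotopy equivalent to a closed hyperbolic $n$-manifold, or a Finsler manifold which maps to one with positive degree. We prove the Besson--Courtois--Gallot inequality for the Hausdorff measure of $Z$, up to a factor $(C\log n)^n$, without any curvature hypothesis. The loss previously known for Finsler metrics was $(Cn)^{n/2}$. We also prove that some loss is necessary. In all large dimensions the sharp inequality for maps of positive degree fails among reversible Finsler manifolds by an exponential factor, for both the Busemann--Hausdorff and the Holmes--Thompson volume.
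\end{abstract}
\maketitle

\section{Introduction}

This paper extends the Besson--Courtois--Gallot inequality \cite{BCG1} to spaces which have neither a curvature bound nor an infinitesimally Euclidean structure. We write $\V$ for $n$-dimensional Hausdorff measure and $h(\widetilde Z)$ for the entropy of the universal cover of $Z$.

\begin{thm}\label{main}
There is a universal constant $C$ with the following property. Let $M$ be a closed oriented hyperbolic $n$-manifold $(n\ge3)$, let $Z$ be a compact length space, and let $f:Z\to M$ be continuous. Assume that either
\begin{enumerate}
\item[(a)] $f$ is a homotopy equivalence, and $d=1$; or
\item[(b)] $Z$ is a closed oriented manifold locally bilipschitz to $\R^n$, and $d=|\deg f|\ge1$.
\end{enumerate}
Then
$$h(\widetilde Z)^n\,\V(Z)\ \ge\ (C\log n)^{-n}\,d\,(n-1)^n\,\V(M).$$
\end{thm}

For Riemannian $Z$ the inequality holds without the factor $(C\log n)^{-n}$ \cite{BCG1}. Storm proved this sharp form, with rigidity, for Alexandrov spaces homotopy equivalent to $M$ \cite{St1,St2}. Connell, Dai, N\'u\~nez-Zimbr\'on, Perales, Su\'arez-Serrato and Wei extended it to noncollapsed RCD spaces \cite{CDNPSW}. All of these spaces have Euclidean tangent spaces almost everywhere. Our second theorem shows that the sharp form does not survive the passage to other tangent norms. Finsler metrics will always be smooth, reversible and strongly convex.

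\begin{thm}\label{counter}
There are $c>0$ and $n_0$ with the following property. For every closed oriented hyperbolic manifold $M$ of dimension $n\ge n_0$ there are a closed connected oriented Finsler $n$-manifold $Z$ and a map $f:Z\to M$ of positive degree, inducing an isomorphism of fundamental groups, such that
$$h(\widetilde Z)^n\,\V(Z)\ \le\ e^{-cn}\,\deg(f)\,(n-1)^n\,\V(M).$$
\end{thm}

We deduce Theorem \ref{counter} from a statement in linear algebra. The volume of a simple $N$-vector in a normed space means the $N$-dimensional Hausdorff measure of the corresponding parallelepiped.

\begin{prop}\label{decomp}
For some $N$ there is a finite-dimensional normed space $Y$, containing Euclidean $\R^N$ isometrically, in which the unit $N$-vector of $\R^N$ is a finite sum of simple $N$-vectors of total volume less than $1$.
\end{prop}

\noindent Thus Hausdorff measure fails to be a convex area density, and it fails at a Euclidean subspace. This cannot happen for $N=2$, by a theorem of Burago and Ivanov \cite{BI2}.

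Besson, Courtois and Gallot asked whether their theorem extends to Finsler metrics \cite[p.~630, question (6)]{BCG2}, and Storm \cite{St1} pointed out that the choice of volume might matter. Hausdorff measure is the Busemann--Hausdorff volume. By the Santal\'o and Bourgain--Milman inequalities (see \cite{P}), the Holmes--Thompson volume lies between $c_0^n\V$ and $\V$ for a universal $c_0>0$, so both theorems hold for it as well. For maps of positive degree and in large dimensions, the answer is therefore negative for both volumes. Earlier work on the question includes \cite{V,BN}. The best bound we know of that applies to all Finsler metrics is due to Abbondandolo, Alves, Sa\u glam and Schlenk \cite[Thm.~1.2]{AASS}. It compares each norm with an ellipsoid, and has $\sqrt n$ where Theorem \ref{main} has $\log n$.

The maps we construct have large degree, and we do not estimate $n_0$. We do not decide whether the sharp inequality for Hausdorff measure holds for homotopy equivalences, or in low dimensions.

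\section{Preliminaries}

The letter $C$ denotes a universal constant which may change from line to line, $\omega_n$ is the volume of the Euclidean unit ball, and $\E$ denotes expectation. We define $h(\widetilde Z)$ as the exponential growth rate of an orbit of $\pi_1(Z)$ in $\widetilde Z$. It equals the volume growth entropy whenever $0<\V(Z)<\infty$. In Theorem \ref{main} it is finite, and it is positive because $\pi_1(Z)$ has exponential growth. So that theorem is trivial when $\V(Z)=\infty$.

\subsection{Hausdorff measure and Jacobians}\label{jacobians}
See \cite{K,AK}. In an $n$-dimensional normed space, $\V$ is the Lebesgue measure giving the unit ball measure $\omega_n$. Equivalently,
\begin{equation}\label{gauss}
\int e^{-\|v\|^2}\,d\V(v)=\pi^{n/2}.
\end{equation}
A compact metric space of finite volume is the disjoint union of an $n$-rectifiable Borel set $R$ and a purely $n$-unrectifiable Borel set $S$. Almost every $x\in R$ has an $n$-dimensional normed tangent space $T_x$. An $L$-Lipschitz map $W$ to a Euclidean space has, at almost every $x\in R$, a differential on $T_x$ of norm at most $L$. If the target is $\R^n$, let $\Jac W(x)$ be the factor by which this differential multiplies $\V$. The area formula states that for Borel sets $E\subset R$,
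$$\int_E\Jac W\,d\V=\int_{\R^n}\#\big(W^{-1}(p)\cap E\big)\,dp.$$
The set $S$ is handled by the following theorem, which Bate \cite{Ba} first proved under a density hypothesis.

\begin{thm}[{\cite[Thm.~1.2]{BW}}]\label{bate}
Let $S$ be a purely $n$-unrectifiable subset of a complete metric space $X$, with $\V(S)<\infty$. Among bounded $1$-Lipschitz maps $W:X\to\R^n$ with the supremum norm, those with $\V(W(S))=0$ are residual, and hence dense.
\end{thm}

\subsection{Normed spaces}
The logarithm in Theorem \ref{main} comes only from the next result.

\begin{thm}\label{position}
For every normed space $X$ of dimension $n\ge2$ there is a volume preserving linear map $T:\R^n\to X$ such that $\E\|Tg\|\le C\sqrt n\log n$, where $g$ is a standard Gaussian vector.
\end{thm}

\noindent Indeed, the theorems of Figiel--Tomczak-Jaegermann and Pisier \cite[Ch.~2--3]{P} give an isomorphism $T$ with $\E\|Tg\|\cdot\E\|(T^{-1})^*g\|_*\le Cn\log n$. Once $T$ is scaled to preserve volume, Urysohn's inequality shows that the second factor is at least $\E|g|\ge\sqrt n/2$.

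We also use Grothendieck's inequality: if a finite real matrix satisfies $|\sum m_{ij}s_it_j|\le1$ whenever $|s_i|,|t_j|\le1$, then $|\sum m_{ij}\langle v_i,w_j\rangle|\le C$ for all unit vectors $v_i,w_j$ in a Hilbert space.

\subsection{Chains and manifolds}
The mass $\mass$ of a polyhedral $n$-chain is its volume counted with multiplicity. The next lemma is essentially due to Burago and Ivanov \cite{BI1}. We give a proof of the form we need.

\begin{lem}\label{chain}
Let $Y$ be a finite-dimensional normed space containing Euclidean $\R^n$. Suppose the unit $n$-vector $\mathbf e$ of $\R^n$ is a sum of simple $n$-vectors of total volume less than $\delta$. Then for every $n$-simplex $\Delta\subset\R^n$ there is a rational polyhedral chain in $Y$ with boundary $\partial\Delta$ and mass less than $\delta\V(\Delta)$.
\end{lem}

\begin{proof}
Extend the standard basis of $\R^n$ to a basis of $Y$, generating a lattice $\Lambda\cong\mathbb Z^n\times\mathbb Z^p$. Approximate the given simple vectors by rational ones, and expand the error in coordinate $n$-vectors. We obtain $\mathbf e=\sum c_i\zeta_i$, where $c_i\in\mathbb Q$, each $\zeta_i$ is the $n$-vector of a lattice parallelepiped $\Pi_i$, and $\delta':=\sum|c_i|\V(\Pi_i)<\delta$.

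Let $\Pi_0$ be the unit cube of $\R^n$. The chain $\sum c_i\Pi_i-\Pi_0$ projects to a rationally null-homologous cycle in $Y/\Lambda$. Working in a $\Lambda$-invariant triangulation, we can therefore write
$$\Pi_0=\sum c_i\Pi_i+\sum(\tau_kE_k-E_k)+\text{a boundary},$$
with finitely many rational chains $E_k$ and translations $\tau_k\in\Lambda$. Sum the translates of this identity by the $L^{2n+p}$ lattice points of $[0,L^2)^n\times[0,L)^p$. After cancellation the terms $\tau_kE_k-E_k$ contribute mass $O(L^{2n+p-1})$. The left side becomes $L^p$ translates of the cube $Q=[0,L^2]^n$, by vectors of length $O(L)$. Each differs from $Q$ by a boundary and a prism over $\partial Q$ of mass $O(L^{2n-1})$. Dividing by $L^p$, we find that $\partial Q$ bounds a rational chain of mass at most $(\delta'+O(1/L))\V(Q)$. Now take $L$ large, and fill almost all of $\Delta$ with finitely many small homothetic copies of $Q$.
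\end{proof}

The following passage from cycles to manifolds is in the spirit of Babenko's work on minimal entropy \cite{Bab}.

\begin{lem}\label{manifold}
Let $X$ be a finite connected simplicial complex whose simplices carry norms compatible along faces, with the induced length metric. Let $z\neq0$ be an integral simplicial $n$-cycle, $n\ge4$, and let $\eps>0$. Then there are an integer $q\ge1$, a closed connected oriented Finsler $n$-manifold $Z$, and a $1$-Lipschitz map $F:Z\to X$ inducing an isomorphism on $\pi_1$, such that $F_*[Z]=q[z]$ and $\V(Z)\le(1+\eps)\,q\,\mass(z)$.
\end{lem}

\begin{proof}
Write $z=\sum m_\sigma\sigma$. For each $\sigma$ take $|m_\sigma|$ suitably oriented discs mapped homeomorphically onto $\sigma$. Their boundaries form a union of spheres mapped to the skeleton $X^{(n-1)}$, where they represent the homology class $\partial z=0$. Rational oriented bordism classes of maps to a finite complex are detected by their Pontryagin numbers \cite{CF}, and spheres have trivial Pontryagin classes. So for some $q\ge1$, the union of $q$ copies of these spheres bounds a compact oriented manifold $V\to X^{(n-1)}$.

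Since $n\ge4$, surgeries on $0$-spheres and circles in the interior of $V$ make $V$ connected and $\pi_1(V)\to\pi_1(X^{(n-1)})=\pi_1(X)$ an isomorphism. Gluing in the discs gives $Z$ and $F$, with the required effect on $\pi_1$ and on homology. By relative simplicial approximation we may take $F$ piecewise linear for a smooth triangulation of $Z$.

The seminorm $\|dF\|$ is continuous on each closed simplex of $Z$, and it is degenerate on $V$. Cover $Z$ by small charts. On each choose a constant smooth strongly convex norm slightly larger than the supremum of $\|dF\|$ there, and combine these norms by a partition of unity. This gives a Finsler metric for which $F$ is $1$-Lipschitz. As the charts shrink, these metrics stay bounded and converge to $\|dF\|$ almost everywhere. By dominated convergence their volumes tend to $q\,\mass(z)$.
\end{proof}

\section{The Proof of Theorem \ref{main}}

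We use the measures of \cite{BCG1}, but replace their barycenter by a Gaussian average modeled on the Steiner point of a convex body. We do not solve for a natural map. Instead we count approximate zeros of this average.

Assume $\V(Z)<\infty$. Lifting $f$ to a finite cover of $M$ does not change $d\,\V(M)$, so we may assume that $f_*$ maps onto $\Gamma=\pi_1(M)$. Let $\bar Z$ be the cover of $Z$ with deck group $\Gamma$, and let $\bar f:\bar Z\to\Hn$ be the lift of $f$, which is proper. Fix $s>h(\widetilde Z)$, a point $o\in\bar Z$, and a visual measure $\nu$ on $\partial\Hn$. For $x\in\bar Z$ let $\mu_x$ be the probability measure proportional to
$$m_x=\sum_{\gamma\in\Gamma}e^{-s\,d(x,\gamma o)}\,\gamma_*\nu .$$
These measures are equivariant and have no atoms.

For $y\in\Hn$ and $\alpha\in\partial\Hn$ let $v_y(\alpha)\in T_y\Hn$ be the unit vector pointing to $\alpha$. With $g$ a standard Gaussian vector in $T_y\Hn$, define
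$$G(x,y,g)=\log\int e^{\sqrt n\,\langle g,v_y\rangle}\,dm_x,\qquad
\mu_{x,y}=\E\Big[e^{\sqrt n\,\langle g,v_y\rangle-G(x,y,g)}\Big]\,m_x .$$
Then $\mu_{x,y}$ is a probability measure, and Gaussian integration by parts gives two formulas for its mean:
\begin{equation}\label{W}
W_y(x):=\int v_y\,d\mu_{x,y}=\frac1{\sqrt n}\,\E\big[G(x,y,g)\,g\big].
\end{equation}
The function $G$ is $s$-Lipschitz in $x$, and hence so is $W_y$. Put $\bar v=\int v_y\,d\mu_x$. By Jensen's inequality the density of $\mu_{x,y}$ with respect to $\mu_x$ is at most $\E\, e^{\sqrt n\langle g,v_y-\bar v\rangle}$. Therefore
\begin{equation}\label{domination}
\mu_{x,y}\le e^{2n}\mu_x .
\end{equation}

Let $R$ and $S$ now denote the lifts to $\bar Z$ of the sets of Section \ref{jacobians}. Put $J(x,y)=\Jac W_y(x)$ if $x\in R$ and $|W_y(x)|\le1/2$, and $J(x,y)=0$ otherwise. We will integrate $J$ in each of its variables.

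\begin{lem}\label{lower}
For every $y$ we have $\int_{\bar Z}J(x,y)\,d\V(x)\ge d\,2^{-n}\omega_n$.
\end{lem}

\begin{proof}
Suppose $\bar f(x_k)\to\alpha\in\partial\Hn$. Write $x_k=\gamma_kx_k'$ with $x_k'$ bounded. Along a subsequence, $\gamma_k$ converges to the constant $\alpha$ at all but one point of $\partial\Hn$. The measures $\mu_{x_k'}$ are bounded by a fixed multiple of the atomless measure $\mu_o$, so $\mu_{x_k}\to\delta_\alpha$. By \eqref{domination}, $W_y(x_k)\to v_y(\alpha)$. Thus, if we identify $\Hn$ with the open unit ball of $T_y\Hn$ by the Poincar\'e model centered at $y$, then $|W_y-\bar f|\to0$ at infinity in $\bar Z$.

Let $B$ be the closed ball of radius $1/2$. By the area formula it is enough to show that almost every point of $B$ has at least $d$ preimages in $R$. In case (b) the linear homotopy from $W_y$ to $\bar f$ is proper over the open unit ball. So $W_y$ has degree $\pm d$ there, and the claim follows.

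In case (a), lift a homotopy inverse of $f$ to a map $\bar k:\Hn\to\bar Z$ with $\bar f\bar k$ at bounded distance from the identity. Let $W''$ be any continuous map with $|W''-W_y|<1/8$. On a large sphere about $y$, the map $W''\bar k$ is within $1/4$ of the radial projection to the unit sphere. Hence $B\subset W''(E)$, where $E$ is the compact set $\{|W_y|\le3/4\}$.

Given $\eps>0$, choose a compact set $S_0\subset S\cap E$ and an open set $O\supset S_0$ such that $D=(O\cup(S\cap E))\setminus S_0$ has volume less than $\eps$. Let $\chi:\bar Z\to[0,1]$ be Lipschitz, equal to $1$ on $S_0$ and to $0$ outside $O$. Theorem \ref{bate} gives an $s$-Lipschitz map $W'$, arbitrarily close to $W_y$, with $\V(W'(S_0))=0$. If it is close enough, then $W''=(1-\chi)W_y+\chi W'$ is $2s$-Lipschitz and within $1/8$ of $W_y$. So
$$B\subset W_y(R)\cup W'(S_0)\cup W''(D),$$
and $\V(B\setminus W_y(R))\le(2s)^n\eps$. Let $\eps\to0$.
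\end{proof}

\begin{lem}\label{jac}
For almost every $x\in R$, every $y$, and every unit vector $u\in T_y\Hn$,
$$\Jac W_y(x)\le\Big(\frac{Cs\log n}{n}\Big)^n\int|\langle u,v_y\rangle|\,d\mu_{x,y}.$$
\end{lem}

\begin{proof}
Let $x$ be a point where all the functions $d(\cdot,\gamma o)$ are differentiable. By dominated convergence, $G$ and $W_y$ are differentiable at $x$ for all $y$ and $g$, and $\|dG\|\le s$. Choose $T:T_y\Hn\to T_x$ as in Theorem \ref{position}. Put $\ell=\E\|Tg\|$ and $A=dW_y\circ T$, so that $\Jac W_y(x)=|\det A|$.

For every orthogonal map $O$, the second formula in \eqref{W} gives
$$\operatorname{tr}(AO)=\frac1{\sqrt n}\,\E\big[dG(TOg)\big]\le\frac{s\ell}{\sqrt n}.$$
So the singular values of $A$ have sum at most $s\ell/\sqrt n$.

Let $\rho$ be the integral in the statement. The density of $\mu_{x',y}$ with respect to $\mu_{x,y}$ lies between $e^{-2s\,d(x,x')}$ and $e^{2s\,d(x,x')}$. By the first formula in \eqref{W}, the differential of $\langle u,W_y\rangle$ therefore has norm at most $2s\rho$. Since $\|T\|\le\sqrt{\pi/2}\,\ell$, the smallest singular value of $A$ is at most $3s\ell\rho$. Applying the arithmetic-geometric mean inequality to the others,
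$$|\det A|\le3s\ell\rho\,\Big(\frac{s\ell}{(n-1)\sqrt n}\Big)^{n-1}.$$
Now use $\ell\le C\sqrt n\log n$.
\end{proof}

\begin{lem}\label{upper}
For almost every $x$ we have $\int_{\Hn}J(x,y)\,dy\le\omega_n\,(Cs\,n^{-1}\log n)^n$.
\end{lem}

\begin{proof}
For ideal points $\alpha_1,\alpha_2,\alpha_3$ write $v_i=v_y(\alpha_i)$ and set
$$\Phi_y=\mathbf 1_{\{|v_1-v_2|\ge1\}}\,\min\big(|v_3-v_1|,\,|v_3-v_2|\big).$$
Suppose $|W_y(x)|\le1/2$. The mean of $|v_1-v_2|^2\le4$ for $\mu_{x,y}^{\otimes2}$ is $2-2|W_y(x)|^2\ge3/2$, so $|v_1-v_2|\ge1$ with probability at least $1/6$. For each such pair, apply Lemma \ref{jac} with $u$ orthogonal to $v_1$ and $v_2$, which is possible since $n\ge3$. Then $|\langle u,v_3\rangle|\le\Phi_y$. Averaging over the pairs and using \eqref{domination}, we get
$$J(x,y)\le\Big(\frac{Cs\log n}{n}\Big)^n\,6e^{6n}\int\Phi_y\,d\mu_x^{\otimes3}.$$
As $\mu_x$ is atomless and independent of $y$, it remains to show that $\int\Phi_y\,dy\le C^n\omega_n$ for distinct $\alpha_i$.

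We have $|v_i-v_j|=2/\cosh r_{ij}$, where $r_{ij}$ is the distance from $y$ to the geodesic $\alpha_i\alpha_j$. Let $t$ be the arclength coordinate of the projection of $y$ to $\alpha_1\alpha_2$, measured from the projection of $\alpha_3$. The geodesics $\alpha_1\alpha_3$ and $\alpha_2\alpha_3$ lie on opposite sides of the hyperplane $t=0$, so $\max(r_{13},r_{23})\ge|t|$. Hence $\Phi_y\le2/\cosh t$, and $\Phi_y$ vanishes outside the tube $\cosh r_{12}\le2$. This tube has volume $3^{(n-1)/2}\omega_{n-1}$ per unit length. Therefore
$$\int_{\Hn}\Phi_y\,dy\le2\pi\,3^{(n-1)/2}\omega_{n-1}\le C^n\omega_n.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The function $J$ is invariant under the diagonal action of $\Gamma$. Integrate it over $(\bar Z\times\Hn)/\Gamma$ in both orders. Lemmas \ref{lower} and \ref{upper} give
$$d\,2^{-n}\,\V(M)\le\Big(\frac{Cs\log n}{n}\Big)^n\V(Z).$$
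Let $s$ decrease to $h(\widetilde Z)$.
\end{proof}

\section{The Proof of Theorem \ref{counter}}

Most of this section is devoted to Proposition \ref{decomp}. Let $\Theta\subset S^{N-1}$ be finite. We identify $\bigwedge^N\ell_\infty(\Theta)$ with the alternating functions on $\Theta^N$. The coordinates of a map $\xi:\Theta\to\R^N$ define the simple $N$-vector
$$D_\xi(\theta_1,\dots,\theta_N)=\det\big(\xi(\theta_1),\dots,\xi(\theta_N)\big),$$
whose volume is
$$\mathcal V(\xi)=\omega_N\Big/\Big|\big\{a\in\R^N:\ |\langle a,\xi(\theta)\rangle|\le1\text{ for all }\theta\in\Theta\big\}\Big|.$$
Let $D$ be the $N$-vector of the inclusion $\Theta\subset\R^N$. Its volume is at most $1$. For an $N$-vector $\zeta$, let $\|\zeta\|$ be the infimum of the total volume over all decompositions of $\zeta$ into simple vectors. We will prove that
\begin{equation}\label{goal}
\text{there are $N$ and $\delta<1$ such that $\|D\|\le\delta$ for every finite $\Theta\subset S^{N-1}$.}
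\end{equation}

Suppose not. By the Hahn--Banach theorem, for every $N$ there are then a finite set $\Theta$ and a linear functional $\lambda$ with
\begin{equation}\label{calibration}
|\lambda(D_\xi)|\le\mathcal V(\xi)\ \text{ for all }\xi,\qquad 1-1/N\le\lambda(D)\le1.
\end{equation}
Think of $\lambda$ as a signed weight on $N$-tuples of directions. We will show that the second variation of $\mathcal V$ forces pairs of these directions to cluster (Lemma \ref{cluster}), while rapidly oscillating maps $\xi$ forbid it (Lemma \ref{decay}).

For functions $f_1,\dots,f_m,U$ on $\Theta$ define the number
$$[f_1,\dots,f_m;U]=\lambda\bigg(D\cdot\frac1{N^m}\sum_{j_1,\dots,j_m}\ \prod_{i=1}^mf_i(\theta_{j_i})\prod_{l\notin\{j_1,\dots,j_m\}}\Big(1-\frac{U(\theta_l)}N\Big)\bigg),$$
where the sum runs over distinct indices in $\{1,\dots,N\}$. This is symmetric and multilinear in the $f_i$, and
\begin{equation}\label{derivative}
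\frac d{dt}[f_1,\dots,f_m;U+tw]=-[f_1,\dots,f_m,w;U+tw].
\end{equation}
Let $g_1,g_2,\dots$ be independent standard Gaussian vectors in $\R^N$, and put $x_a(\theta)=\langle g_a,\theta\rangle$. A function of $\theta$ and finitely many variables $x_a$ is then a random function on $\Theta$. We write $\partial_a=\partial/\partial x_a$. In the next lemma and its applications, all functions are smooth in the $x_a$, and bounded together with their derivatives.

\begin{lem}\label{test}
Let $a_1<\dots<a_m$, and let $u_i$ depend only on $\theta,x_1,\dots,x_{a_i}$. Suppose that $\sum|u_i|-c\le U\le N$ for a constant $c\ge0$. If $N$ is large enough in terms of $m$, then
$$\big|\E\,[\partial_{a_1}u_1,\dots,\partial_{a_m}u_m;U]\big|\le2^me^c.$$
\end{lem}

\begin{proof}
With independent random signs $\epsilon_i$, put
$$\xi(\theta)=\Big(1-\frac UN\Big)\theta+\frac1N\sum_i\epsilon_iu_i\,g_{a_i}.$$
Expand $D_\xi$ by multilinearity in its columns. Each $g_{a_i}$ can occur at most once. Multiplying by $\prod\epsilon_i$ and averaging over the signs leaves the terms in which every $g_{a_i}$ occurs, say in column $j_i$.

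Now integrate by parts in each $g_{a_i}$. This replaces $g_{a_i}$ by $\theta_{l_i}$, differentiates the scalar coefficient in the variable $x_{a_i}(\theta_{l_i})$, and sums over $l_i$. The determinant vanishes unless $(l_i)$ is a permutation of $(j_i)$. So $U$ is never differentiated, and each $u_i$ is differentiated exactly once. Since $\partial_{a_k}u_i=0$ for $k>i$, only the identity permutation contributes. Thus
$$\E\Big(\lambda(D_\xi)\prod\epsilon_i\Big)=\E\,[\partial_{a_1}u_1,\dots,\partial_{a_m}u_m;U].$$

The values of $\xi$ lie in $1+c/N$ times the convex hull of the unit ball and the points $\pm g_{a_i}$. Hence $\mathcal V(\xi)\le e^c\beta$, where $1/\beta$ is the probability that a uniform point $a$ of the unit ball satisfies $|\langle a,g_{a_i}\rangle|\le1$ for all $i$. As $N\to\infty$, the density of the projection of $\sqrt Na$ to an $m$-dimensional subspace converges locally uniformly to the standard Gaussian density. It follows first that
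\begin{equation}\label{beta}
\beta\le C_m\max\big(1,\ \max_i|g_{a_i}|/\sqrt N\big)^m
\end{equation}
for large $N$, so $\beta$ is uniformly integrable. Second, the vectors $g_{a_i}/\sqrt N$ are asymptotically orthonormal, so $\beta\to p^{-m}$ in probability. Here $p>2/3$ is the Gaussian measure of $[-1,1]$. Therefore $\E\beta\le2^m$ for large $N$, and \eqref{calibration} finishes the proof.
\end{proof}

Taking $u_i=f_i(\theta)\sin x_i$ and using $\E\cos x_i=e^{-1/2}$, we see that for large $N$ and arbitrary functions on $\Theta$,
\begin{equation}\label{bounded}
\big|[f_1,\dots,f_m;U]\big|\le C_m\qquad\text{if }|f_i|\le1\text{ and }|U|\le1.
\end{equation}
Write $[f,f';0]=\sum m_{\theta\theta'}f(\theta)f'(\theta')$, and put
$$r_k^N=\sum m_{\theta\theta'}\langle\theta,\theta'\rangle^k .$$
Grothendieck's inequality, applied to the unit vectors $\theta^{\otimes k}$, gives $|r_k^N|\le C$. From now on $N\to\infty$ along a subsequence on which every $r_k^N$ has a limit $r_k$.

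Let $H_k$ be the orthonormal Hermite polynomials for the standard Gaussian measure on $\R$, and let $\hat p_k$ denote the coefficients of a square integrable function $p$. Mehler's formula reads
$$\E\,p(x_1(\theta))\,q(x_1(\theta'))=\sum_k\hat p_k\hat q_k\langle\theta,\theta'\rangle^k.$$
Consequently $\E\,[p(x_1),q(x_1);0]$ converges to the bounded bilinear form $Q(p,q)=\sum r_k\hat p_k\hat q_k$.

\begin{lem}\label{cluster}
For every even $k\ge0$ we have $r_k\ge(k+2)^{-2}$.
\end{lem}

\begin{proof}
Write $g=g_1$ and $x=x_1$. Let $\phi$ be an even smooth compactly supported function on $\R$, and put $u=x\phi'-\phi$. For small $\eps$ consider the odd map
$$\xi(\theta)=\psi\,\theta+\frac{\eps\phi'(x)}N\,g,\qquad\psi=1-\frac{\eps u(x)}N,$$
defined on the whole sphere. If $a$ is a unit vector and $v=\langle g,a\rangle$, then
$$\langle a,\xi(\theta)\rangle=1+\frac\eps N\big(\phi(x)+\phi'(x)(v-x)\big)-\frac\psi2|a-\theta|^2 .$$
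Assume that $|\eps\phi''|\le1/4$ and $\psi\ge1/2$. If $|g|^2\le2N$, then $(v-x)^2\le2N|a-\theta|^2$, and Taylor's formula bounds the right side by $1+\eps\phi(v)/N$. Polar coordinates then give
$$\mathcal V(\xi)\le\Big(\int_{S^{N-1}}e^{-\eps\phi(\langle g,a\rangle)}\,da\Big)^{-1},$$
where $da$ is the uniform probability measure. By \eqref{beta}, the event $|g|^2>2N$ contributes $o(1)$ to $\E\mathcal V(\xi)$. Thus
\begin{equation}\label{secondvol}
\limsup_{N\to\infty}\E\,\mathcal V(\xi)\le\frac1{\E\, e^{-\eps\phi}}
=1+\eps\,\E\phi+\eps^2\Big((\E\phi)^2-\frac12\E\phi^2\Big)+O(\eps^3),
\end{equation}
where the expectations on the right are Gaussian means on $\R$.

On the other hand, the expansion in the proof of Lemma \ref{test} gives
$$\E\,\lambda(D_\xi)=\E\,[\ ;\eps u]+\eps\,\E\,[\phi'';\eps u].$$
We expand this in $\eps$ using \eqref{derivative}. By \eqref{bounded} the remainder is uniform in $N$. We have $\E\,[p(x);0]=\lambda(D)\,\E p$, and $\E(\phi''-u)=\E\phi$. Hence
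$$\liminf_{N\to\infty}\E\,\lambda(D_\xi)=1+\eps\,\E\phi+\eps^2\Big(\frac12Q(u,u)-Q(\phi'',u)\Big)+O(\eps^3).$$
Comparison with \eqref{secondvol} yields
$$Q(u-\phi'',u-\phi'')-Q(\phi'',\phi'')\le2(\E\phi)^2-\E\phi^2 .$$

Since $Q$ is bounded, this inequality extends to even polynomials $\phi$ by a cutoff. Take $\phi=H_k$ with $k\ge2$ even. Then $u-\phi''=(k-1)H_k$ and $\phi''=\sqrt{k(k-1)}\,H_{k-2}$, so
$$r_{k-2}\ge\frac{k-1}k\,r_k+\frac1{k(k-1)}.$$
The $r_k$ are bounded, and the product of $(k-1)/k$ over even $k$ diverges to zero. Iterating the inequality therefore shows that $r_k\ge0$ for all even $k$. One more application gives $r_k\ge1/((k+1)(k+2))$.
\end{proof}

Now put $\kappa=1440$, $b(x)=1+\frac12\cos\kappa x$, and $b_j=b(x_1)\cdots b(x_j)$, with $b_0=1$.

\begin{lem}\label{decay}
If $N$ is large enough in terms of $j$, then $|\E\,[b_j,b_j;0]|\le16e^2\,(11/10)^j$.
\end{lem}

\begin{proof}
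We prove the following by downward induction on $a\in\{0,\dots,j\}$. Let $a_1<\dots<a_m\le a$, let $u_i$ depend only on $x_1,\dots,x_{a_i}$, and let $U$ depend only on $x_1,\dots,x_a$. Suppose that $A>0$ and
$$\sum|u_i|+Ab_a\le U\le(3/2)^a .$$
Writing $\mathbf f$ for the list $\partial_{a_1}u_1,\dots,\partial_{a_m}u_m,b_j,b_j$, we claim that
\begin{equation}\label{induction}
|\E\,[\mathbf f;U]|\le16e\cdot2^mA^{-2}\,(11/10)^{j-a}.
\end{equation}

For $a=j$, apply Lemma \ref{test} with $c=0$ and the two extra functions $\frac A2b_j\sin x_{j+1}$ and $\frac A2b_j\sin x_{j+2}$. Averaging over $g_{j+1}$ and $g_{j+2}$ gives $\frac{A^2}{4e}|\E\,[\mathbf f;U]|\le2^{m+2}$, which is \eqref{induction}.

For $a<j$ put
$$u_{m+1}=\frac A4\,b_a\sin\kappa x_{a+1},\qquad w=A(b_{a+1}-b_a)=\frac2\kappa\,\partial_{a+1}u_{m+1}.$$
By \eqref{derivative},
$$[\mathbf f;U]=[\mathbf f;U+w]+\frac2\kappa\int_0^1[\mathbf f,\partial_{a+1}u_{m+1};U+tw]\,dt.$$
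Since $|w|\le\frac A2b_a\le\frac12U$, we have $U+tw\le(3/2)^{a+1}$. The first term on the right satisfies the hypothesis for $a+1$ with the same $m$ and $A$. The integrand satisfies it with $m+1$ and $A/6$, because
$$U+tw\ge\sum_{i\le m}|u_i|+\frac A2b_a\ge\sum_{i\le m+1}|u_i|+\frac A6b_{a+1}.$$
As $1+\frac2\kappa\cdot2\cdot36=11/10$, this proves \eqref{induction}.

Finally take $a=m=0$ and $U=A=1$, and note that $[b_j,b_j;1]=(1-1/N)^{N-2}\,[b_j,b_j;0]$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{decomp}]
Let $K(\rho)=\sum\hat b_k^2\rho^k$, where $\hat b_k$ are the Hermite coefficients of $b$, and write $K(\rho)^j=\sum p_k\rho^k$. The $p_k$ are nonnegative, and they vanish for odd $k$ because $b$ is even. Also $K(1)=\E b^2\ge9/8$ and $K'(1)=\E(b')^2\le\kappa^2$. So $p_k/K(1)^j$ is a probability distribution on the even integers, with mean at most $j\kappa^2$.

By independence and Mehler's formula, $\E\,[b_j,b_j;0]\to\sum p_kr_k$. Lemma \ref{decay}, Lemma \ref{cluster} and Jensen's inequality now give
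$$16e^2\,(11/10)^j\ \ge\ \sum_kp_kr_k\ \ge\ \frac{(9/8)^j}{(j\kappa^2+2)^2}.$$
This is false for large $j$. The contradiction proves \eqref{goal}.

Fix $N$ and $\delta$ as in \eqref{goal}, and choose $\eps>0$ with $(1-\eps)^N>\delta$. Embed $\R^N$ in $Y=\R^\Theta$ by $a\mapsto\langle a,\cdot\rangle$, with $\Theta$ so dense that $\|a\|_\infty\ge(1-\eps)|a|$. Give $Y$ the norm whose unit ball is the convex hull of the Euclidean unit ball of $\R^N$ and the cube $[-1+\eps,1-\eps]^\Theta$. This norm is Euclidean on $\R^N$, and it is at most $(1-\eps)^{-1}\|\cdot\|_\infty$. The unit $N$-vector of $\R^N$ is $D$, and volumes have grown by at most the factor $(1-\eps)^{-N}$. The proposition follows.
\end{proof}

It remains to insert this decomposition into every simplex of $M$.

\begin{proof}[Proof of Theorem \ref{counter}]
Take $N$ and $Y$ from Proposition \ref{decomp}, and let $\delta<1$ exceed the total volume of the decomposition. Let $n\ge n_0=\max(N,4)$ and $k=\lfloor n/N\rfloor$. The $\ell_2$-sum $Y_n$ of $k$ copies of $Y$ and one of $\R^{n-kN}$ contains Euclidean $\R^n$. By \eqref{gauss}, volume is multiplicative under $\ell_2$-sums. So the unit $n$-vector of $\R^n$ is a sum of simple vectors of total volume less than $\delta^k$. We have $\delta^k\le e^{-2cn}$ for $c=|\log\delta|/(4N)$.

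Let $M'$ be $M$ with a piecewise flat metric which is $(1+\eps)$-bilipschitz to the hyperbolic one. Place each oriented $n$-simplex $\Delta$ of $M'$ isometrically in $\R^n\subset Y_n$. Lemma \ref{chain} gives a rational chain $S_\Delta$ with $\partial S_\Delta=\partial\Delta$ and $\mass(S_\Delta)\le e^{-2cn}\V(\Delta)$. Choose a convex polytope in $Y_n$ containing $\Delta$ and $S_\Delta$, and glue it to $M'$ along $\Delta$. Doing this for every $\Delta$ produces a polyhedral length space $X$ with a deformation retraction $r:X\to M'$. A path through an added polytope between two points of $\Delta$ is no shorter than the segment joining them in $\Delta$. Hence the universal cover of $M'$ embeds isometrically in $\widetilde X$, and
$$h(\widetilde X)\le(1+\eps)(n-1).$$

Choose $p\ge1$ so that the cycle $z=p\sum S_\Delta$ is integral, and triangulate $X$ so that $z$ is simplicial. Each $S_\Delta-\Delta$ bounds in its polytope, so $r_*[z]=p[M]$. Let $q$ and $F:Z\to X$ be given by Lemma \ref{manifold}, and put $f=r\circ F$. Then $f$ has degree $pq$ and induces an isomorphism on $\pi_1$. Since $F$ is $1$-Lipschitz and an isomorphism on $\pi_1$, we have $h(\widetilde Z)\le h(\widetilde X)$. Altogether
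$$h(\widetilde Z)^n\,\V(Z)\le(1+\eps)^{2n+1}e^{-2cn}\,pq\,(n-1)^n\,\V(M).$$
For small $\eps$ this is the required inequality.
\end{proof}

\end{document}
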